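\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}

\title{Virtually special fillings in logarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a hyperbolic three-manifold of finite volume with any number of cusps. We show that every sufficiently long Dehn filling $M(\gamma)$ has a cover of degree at most $C\log|\gamma|$ whose fundamental group embeds in a right-angled Artin group. In particular this cover is Haken. If $M$ has one cusp there is a matching lower bound for every long slope. It follows that a closed hyperbolic three-manifold of bounded volume and small systole $\epsilon$ has such a cover of degree $O(\log(1/\epsilon))$.
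\end{abstract}

\maketitle

\section{Introduction}

All three-manifolds below are compact, connected and orientable. One is {\em cusped} if its boundary is a non-empty union of tori and its interior has a complete hyperbolic metric of finite volume. It is {\em special} if its fundamental group embeds in a finitely generated right-angled Artin group. A non-abelian subgroup of such a group maps onto a free group of rank two \cite{AM}, so a closed hyperbolic manifold which is special is Haken. We identify the fundamental group of each boundary torus with $\Z^2$. If $\gamma=(\gamma_1,\dots,\gamma_r)$ consists of one slope on each torus, then $M(\gamma)$ is the Dehn filling and $|\gamma|=\max|\gamma_i|$.

Cooper and Walsh \cite{CW} showed that a bundle whose fiber has one boundary component has infinitely many virtually Haken fillings, provided it is not a semi-bundle or a solid torus. This complemented work of Cooper and Long \cite{CL} on manifolds which do not fiber. Agol \cite{Agol}, using work of Wise \cite{Wise} and Kahn and Markovic \cite{KM}, later proved that every closed hyperbolic three-manifold has a special finite cover. His theorem applies to all long fillings of a cusped manifold, but does not say how the degree of the cover depends on the slope.

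\begin{theorem}\label{main}
Suppose that $M$ is cusped, with $r$ boundary tori. There is a constant $C$ such that the following hold whenever $|\gamma_i|>C$ for every $i$.
\begin{enumerate}
\item $M(\gamma)$ has a special, hence Haken, cover of degree at most $C\log|\gamma|$. The right-angled Artin group has dimension at most $C$, and every component of the pre-image of the core curves has infinite order in the first homology of the cover.
\item If $r=1$ then every special cover of $M(\gamma)$ has degree at least $C^{-1}\log|\gamma|$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{volume}
For each $V$ there is $C_V$ such that every closed hyperbolic three-manifold with volume at most $V$ and systole $\epsilon$ has a special cover of degree at most $C_V\log(2+1/\epsilon)$.
\end{corollary}

Thus for one cusp the least degree of a special cover is determined, up to a bounded factor, for every long slope. The last assertion of (1) gives a surface of invariant slope $\gamma$, in the sense of \cite{CW}, in the corresponding cover of $M$. We do not estimate $C$ in terms of $M$, and we obtain no bound on the degree of a fibered cover.

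The cover is built by a version of Agol's coloring and gluing argument \cite{Agol}, carried out in the universal cover as in Shepherd's account \cite{Shep}. The main idea is to give each hyperplane an {\em address} which it shares with only boundedly many others. The faces to be glued then have bounded size, and can be matched at bounded cost using the canonical completion of Haglund and Wise \cite{HW}. Each hyperplane also has three {\em heights}, which supply three extra generators of the Artin group and detect the core curves. The gluing is described in Section \ref{glue}. Addresses and heights are constructed in Section \ref{tori}, where the logarithm appears as the length of a binary multiplication.

\section{Hyperplanes and gluing}\label{glue}

Let $G=\pi_1M$, with peripheral subgroups $P_1,\dots,P_r$. Sageev's construction, applied to finitely many of the closed quasi-Fuchsian surfaces of Cooper and Futer \cite{CF}, gives a cocompact action of $G$ on a CAT(0) cube complex $X$. Each $P_i$ has a fixed point, and each cell stabilizer is finite or has finite index in a conjugate of some $P_i$. For this see Einstein and Groves \cite[Theorem 3.1 and its proof]{EG}. The hyperplane stabilizers are commensurable with conjugates of the surface groups, so they contain no parabolics. Hence cubes of positive dimension have trivial stabilizer, $P_i$ is the stabilizer of a unique vertex $v_i$, and vertices outside the orbits of the $v_i$ have trivial stabilizer. After subdividing $X$ we may give the hyperplanes $G$--invariant transverse orientations. We write $G_v$ and $G_W$ for the stabilizers of a vertex $v$ and a hyperplane $W$.

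We also use the theorem of Minasyan and Mineh \cite[Theorem 2.2]{MM} that a product of finitely many finitely generated subgroups of $G$ is closed in the profinite topology.

\begin{lemma}\label{kernel}
There is a normal subgroup $K$ of $G$, with $G/K$ virtually abelian, such that:
\begin{enumerate}
\item $K\cap P_i=1$ for each $i$, and $K\cap G_W$ has finite index in $G_W$ for each $W$.
\item Suppose $W$ and $W'$ are dual to distinct edges with a common vertex. Then $KW\ne KW'$, and if some $K$--translate of $W'$ crosses $W$ then $W'$ crosses $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $P=P_i$ and a slope $\beta\in P$. Regard the universal cover $\tilde M$ as upper half-space minus small horoballs, with $P$ preserving a horizontal boundary plane $E$. By \cite[Theorem 1.2]{CF} there is an immersed quasi-Fuchsian surface with slope $\beta$. It gives a finitely generated $H<G$ acting cocompactly on a properly embedded surface $A\subset\tilde M$ which meets $E$ in a single line $\ell$. This line is invariant under a multiple of $\beta$. The surface $A$ is within bounded distance of the convex hull of its limit set, so it lies between two vertical planes parallel to $\beta$.

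For one $W$ in each $G$--orbit choose a path-connected $G_W$--cocompact subset of $\tilde M$. Call these sets and their translates {\em patches}. The group $G_W$ is convex cocompact, so a patch is at bounded Hausdorff distance from the convex hull of its limit set. These hulls therefore have bounded Euclidean height, and so patches have bounded Euclidean diameter. Hence there is $x\in P$ such that $A\cap xA=\emptyset$ and no patch meets both $A$ and $xA$.

Consider the elements $g\in G$ with one of the following properties:
\begin{itemize}
\item $gA$ meets $A$ and $g\notin H$;
\item $gA$ meets $E$ and $g\notin PH$;
\item $gxA$ meets $A$, or some patch meets both $gxA$ and $A$.
\end{itemize}
By cocompactness they form a finite union of translates of products of at most three finitely generated subgroups. The identity is not among them, so some normal subgroup $G_1$ of finite index contains none of them. The images of $A$ and $xA$ in $G_1\backslash\tilde M$ are then disjoint embedded surfaces. Reading off intersections with them defines $\psi\colon G_1\to\Z_2*\Z_2$. The image of a patch misses one of the two surfaces, so $\psi(G_1\cap G_W)$ is finite for every $W$.

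The pre-images of the two surfaces meet $E$ in the families of disjoint lines $P'\ell$ and $xP'\ell$, where $P'=P\cap G_1H$. An element of $P'$ which advances the first family by one step does the same to the second. So the families alternate, and $\psi(y)$ has infinite order whenever $y\in P\cap G_1$ is not a multiple of $\beta$.

Do this for two slopes on each torus, and let $K_1$ be the intersection of the finitely many conjugates of the kernels. Then $G/K_1$ is virtually abelian and $K_1$ satisfies (1). It follows from (1) that each hyperplane crosses only finitely many $K_1$--orbits of hyperplanes, and that $G_v$ acts freely on the set of these orbits. The latter implies that each orbit is dual to only finitely many edges at $v$. Thus only finitely many $G$--orbits of pairs of edges violate (2) for $K_1$. For each such pair the offending elements lie in finitely many double cosets $G_WgG_{W'}$ which miss the identity. Let $K$ be the intersection of $K_1$ with a normal subgroup of finite index which avoids all these double cosets.
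\end{proof}

Let $\Gamma$ be the graph whose vertices are the $K$--orbits $\bar W$ of hyperplanes, two being adjacent if they have representatives which cross. If an edge $e$ of $X$ is dual to $W$ we put $\bar e=\bar W$. The graph $\Gamma$ is locally finite, and $G/K$ acts on it with finite stabilizers and finitely many orbits. So the size of a ball $B(\xi,R)$ in $\Gamma$ is bounded by a polynomial in $R$. Each $P_i$ acts freely on the vertices of $\Gamma$.

We color $\Gamma$ by the local rule of Cole and Vishkin \cite{CV}. A {\em name} is a binary string of length $b$; there are $n=2^b$ names, which we also number $1,\dots,n$. Suppose the vertices near $\xi$ have distinct names. For each $\xi'\ne\xi$ in $B(\xi,3)$ record the first position where the names of $\xi$ and $\xi'$ differ, together with the digit of $\xi$ in that position. The set of these pairs is the {\em color} of $\xi$. Distinct vertices at distance at most $3$ have different colors. The number $k$ of possible colors is bounded by a polynomial in $b$; number them $1,\dots,k$. Put $R=3+2k$, and fix $b$ so large that every ball of radius $2R$ has at most $n$ vertices.

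\medskip
\noindent{\bf Definitions}\quad A {\em label} consists of a name, a {\em tag} in $\Z$, an {\em address} in $\Z^2$ and a {\em height} in $\Z^3$. The group $\Z^3$ acts on labels by adding to the height. For a vertex $v$ of $X$ let $\cN(v)$ be the union of the balls $B(\bar e,R)$ over the edges $e$ at $v$. A {\em labelling at $v$} assigns a label to each vertex of $\cN(v)$, with distinct names on each of these balls. If $\bar e$ has color $j$, the {\em type} of $e$ is the restriction of the labelling to $B(\bar e,3+2j)$.

\medskip
The type of $e$ includes the labels on $B(\bar e,5)$. If $\bar e'$ is adjacent to $\bar e$, then the type of $e$ determines the color of $e'$, and when that color is smaller it determines the type of $e'$.

\medskip
\noindent{\bf Definition}\quad A {\em $j$--stack of multiplicity $D$} is a $(G\times\Z^3)$--set $\Omega=\bigsqcup_v\Omega_v$ lying over the vertices of $X$, with a labelling $f_\omega$ at $v$ for each $\omega\in\Omega_v$. Here $\Z^3$ acts trivially on $X$, and $f_{(g,h)\omega}(g\xi)=f_\omega(\xi)+h$. We require the following for each oriented edge $e$ from $v$ to $v'$.
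\begin{itemize}
\item[(S1)] The map $\omega\mapsto f_\omega(\bar e)$ is at most $D$--to--one on $\Omega_v$.
\item[(S2)] Each function on $B(\bar e,R)$ is the restriction of $f_\omega$ for equally many $\omega$ in $\Omega_v$ and in $\Omega_{v'}$.
\item[(S3)] There is given a bijection $T_e$ between the subsets of $\Omega_v$ and $\Omega_{v'}$ where $e$ has color greater than $j$, and it preserves the type of $e$. These bijections are equivariant and $T_{e^{-1}}=T_e^{-1}$. Their composite around a square is the identity when both hyperplanes of the square have color greater than $j$.
\end{itemize}
For $j=k$ condition (S3) is vacuous.

\begin{proposition}\label{gluing}
For each $D$ there is a finite group $Q$ with the following property. If $j\ge1$ and $\Omega$ is a $j$--stack of multiplicity $D$, then $\Omega\times Q$, with the action and labellings coming from $\Omega$, can be made a $(j-1)$--stack of multiplicity $D|Q|$.
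\end{proposition}

\begin{proof}
For each graph $\Theta$ on a set of names let $\cC_\Theta$ be the right-angled Coxeter group, in which adjacent names commute. Let $\cC$ be the product of these finitely many groups. Let $m$ bound the number of $(K\cap G_U)$--orbits of edges dual to a hyperplane $U$. Define $Q$ to be the quotient of $\cC$ by the intersection of all its subgroups of index at most $mD$.

Suppose $T_e\omega$ is defined. At most one neighbor $\xi$ of $\bar e$ has color $j$. If there is none put $\kappa(\omega,e)=1$. Otherwise the names identify the subgraph of $\Gamma$ spanned by the neighbors of $\xi$ with some $\Theta$. Let $\kappa(\omega,e)\in\cC_\Theta\le\cC$ be the name of $\bar e$. This depends only on the labels on $B(\bar e,4)$, so opposite sides of a square as in (S3) receive the same element. If both elements on the square are non-trivial then they come from the same $\xi$, because vertices of color $j$ are more than $3$ apart. In that case they commute. Hence
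\[T_e(\omega,q)=(T_e\omega,\ q\,\kappa(\omega,e))\]
makes $\Omega\times Q$ a $j$--stack. It remains to define $T_e$ where $e$ has color $j$.

Fix a hyperplane $U$ and a type $\tau$ of color $j$ at $\bar U$, and let $\Theta$ be the graph given by the neighbors of $\bar U$. Regard $U$ as a CAT(0) cube complex whose vertices are the edges $e$ of $X$ dual to $U$. Each such $e$ has ends $e^-$ and $e^+$. Each edge of $U$ is dual to a hyperplane crossing $U$, so $\tau$ gives it a name and a color. Let $Y$ be a component of the union of the cubes of $U$ all of whose edges have color greater than $j$. Then $Y$ is convex in $U$, and so simply connected. Let $H$ be the stabilizer of $(U,\tau,Y)$ in $G\times\Z^3$. It preserves the height of $\bar U$, so $H\le G$. It acts freely on the vertices of $Y$. There are at most $m$ orbits, because $K\cap G_U$ preserves $\tau$.

For a vertex $e$ of $Y$ consider the elements of $\Omega_{e^\pm}$ for which $e$ has type $\tau$. By (S3) these sets form two flat bundles over $Y$, one for each sign. Let $\Phi^\pm$ be their sets of parallel sections. These are $H$--sets, and $|\Phi^+|=|\Phi^-|\le D$ by (S1) and (S2). Fix a vertex $e_0$ of $Y$. Reading names along a path from $e_0$ to $ge_0$ defines a homomorphism $\eta\colon H\to\cC_\Theta$. The corresponding sets of sections for $\Omega\times Q$ are $\Phi^\pm\times Q$, with action $g(s,q)=(gs,q\,\eta(g)^{-1})$. Let $H_0$ be the kernel of $H\to Q$.

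We claim that $H_0$ acts trivially on $\Phi^\pm$. By Lemma \ref{kernel}(2) the edges of $Y$ at a vertex have distinct names, and two of them span a square if their names are adjacent in $\Theta$. Let a name act on the vertices of $Y$ by swapping the ends of each edge with that name and fixing all other vertices. Suppose $c$ and $c'$ are adjacent. If both occur at $e$ then they commute at $e$ because of the square. If only $c$ occurs at $e$ then $c'$ does not occur at $e\cdot c$, for otherwise there would again be a square. So they commute at $e$ in every case. We obtain a right action of $\cC_\Theta$ on $Y^{(0)}$ which commutes with $H$, and $e_0\cdot\eta(g)=ge_0$. The induced action on $H\backslash(Y^{(0)}\times\Phi^\pm)$ factors through $Q$, since this set has at most $mD$ elements. Thus if $g\in H_0$ then $(e_0,s)$ and $(ge_0,s)$ lie in one $H$--orbit. As $H$ acts freely on $Y^{(0)}$ this gives $gs=s$, which proves the claim.

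It follows that $\Phi^-\times Q$ and $\Phi^+\times Q$ are free $H/H_0$--sets of the same size, so they are isomorphic. Choose an isomorphism for one triple $(U,\tau,Y)$ in each $(G\times\Z^3)$--orbit, and extend equivariantly. Evaluating sections at $e$ defines $T_e$ in color $j$. It takes parallel sections to parallel sections, and this is the condition in (S3) for the squares with a hyperplane of color $j$.
\end{proof}

\section{Patterns on tori}\label{tori}

To start the gluing we need addresses and heights which satisfy (S2). They will be read off from positions on the boundary tori, in a way whose statistics do not notice small displacements.

\medskip
\noindent{\bf Definitions}\quad Let $L<\Z^2$ have finite index and let $\phi\colon L\to\Z$ be a homomorphism. A {\em pattern} is an $n$--tuple $F$ of maps $F_c\colon\Z^2\to\Z^2\times\Z^3$, giving an address and a height, such that translation by $y\in L$ preserves addresses and adds $\phi(y)(1,1,1)$ to heights. A {\em state} is an element of $(\Z^2\times\Z^3)^n$ modulo adding the same vector to all $n$ heights. It is {\em level} if one of the three height coordinates is the same in all $n$ entries. Fix an integer $\rho\ge1$. A {\em shift} is an $n$--tuple $\delta$ of integer vectors $\delta_c\in[-\rho,\rho]^2$. Write $[x,\delta]$ for the state of $(F_c(x+\delta_c))_c$. In the free abelian group on the states put
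\[\mu_\delta(F)=\sum_{x\in\Z^2/L}[x,\delta].\]

\begin{proposition}\label{patterns}
Given $n$, $\rho$ and $r$ there is $C_0$ with the following property. Let $\gamma_1,\dots,\gamma_r$ be primitive vectors and let $d\ge C_0\log|\gamma|$ be an integer. Put
\[L_i=\{y:\ d\mid\det(\gamma_i,y)\},\qquad \phi_i(y)=2\det(\gamma_i,y)/d.\]
Suppose no $L_i$ has a non-zero vector shorter than $C_0$. Then there are patterns $F^i$ for $(L_i,\phi_i)$ such that:
\begin{enumerate}
\item Each $F^i_c$ takes each address at most $C_0$ times on $\Z^2/L_i$.
\item The sum $\mu_\delta(F^i)+\mu_{-\delta}(F^i)$ is independent of $i$ and of the shift $\delta$.
\item Every state in this sum is level.
\end{enumerate}
\end{proposition}

We draw a pattern by thinking of each lattice point as a unit square. A {\em crossing} is a corner of these squares such that, on the box of radius $4\rho$ about it, one $F_c$ changes exactly across the vertical line through the corner, another $F_{c'}$ changes exactly across the horizontal line, and the rest are constant. Its {\em defect} is the combination $\mathrm{NE}-\mathrm{NW}-\mathrm{SE}+\mathrm{SW}$ of the states in the four quadrants. We place this in a copy of the group of states indexed by the ordered pair $(c,c')$. A pattern is {\em tidy} if every box $x+[-\rho,\rho]^2$ on which more than one $F_c$ is non-constant contains a crossing. The defect of a tidy pattern is the sum of the defects of its crossings on $\R^2/L$. Reflecting a picture in a horizontal or vertical line negates its defect.

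\begin{lemma}\label{defect}
If $F$ is tidy and has defect zero then $\mu_\delta(F)+\mu_{-\delta}(F)=2\mu_0(F)$ for every shift $\delta$.
\end{lemma}

\begin{proof}
Write $\delta_c=(s_c,t_c)$, and let $\delta^c$ be the shift obtained from $\delta$ by making all the other entries zero. The expression
\[[x,\delta]-[x,0]-\sum_c\big([x,\delta^c]-[x,0]\big)\]
vanishes unless there is a crossing whose vertical line separates $x$ from $x+\delta_c$ and whose horizontal line separates $x$ from $x+\delta_{c'}$. Summed over $x$, each crossing contributes $s_ct_{c'}$ times its defect. The same holds for $-\delta$. Also
\[\mu_{\delta^c}+\mu_{-\delta^c}-2\mu_0=\sum_x\big([x,\delta^c]+[x+\delta_c,-\delta^c]-[x,0]-[x+\delta_c,0]\big).\]
Here a term vanishes unless both $F_c$ and another entry change between $x$ and $x+\delta_c$. Each crossing involving $c$ contributes $-s_ct_c$ times its defect. Altogether $\mu_\delta+\mu_{-\delta}-2\mu_0$ is the sum over the crossings of $2s_ct_{c'}-s_ct_c-s_{c'}t_{c'}$ times the defect. For each pair $(c,c')$ this sum is zero.
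\end{proof}

A {\em band of weight $w\in\Z^2\times\Z^3$} consists of $n$ parallel rectilinear curves, at least $10\rho$ apart and numbered in order. The numbering gives it a transverse direction. Crossing the $c$th curve in this direction adds $w$ to $F_c$. Away from the bands all the $F_c$ will be equal. An {\em address band} has weight in $\Z^2$. A {\em height band} has weight a multiple of one of the basis vectors $\varepsilon_1,\varepsilon_2,\varepsilon_3$ of $\Z^3$.

Suppose a vertical band of weight $w$ crosses a horizontal band of weight $w'$, and that $\lambda$ is the address in the quadrant behind both. Write $[w,w']_\lambda$ for the total defect if the bands are directed east and north. Reversing the direction of either band, with the same address behind both, changes the sign. The height behind the bands plays no role.

\begin{lemma}\label{bubbles}
Let $w,w',w''$ be weights of height bands. In a region where all $F_c$ have one constant value, with address $\lambda$, one can insert a tidy picture whose defect is plus or minus any one of:
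\begin{enumerate}
\item $[w,w']_\lambda+[w',w]_\lambda$;
\item $[w+w',w'']_\lambda-[w,w'']_\lambda-[w',w'']_\lambda$, if $w$ and $w'$ lie on the same axis;
\item $[w,w']_\lambda-[w,w']_{\lambda'}$, for any address $\lambda'$.
\end{enumerate}
The size of the picture depends only on $n$ and $\rho$. Its states are level, and it uses only the addresses shown.
\end{lemma}

\begin{proof}
Use rectangular bands directed inwards, and reflect the picture to change the sign. For (1) take two squares, of weights $w$ and $w'$, which overlap at a corner.

For (2) take a rectangle of weight $w+w'$. Along the middle of its left side let it split into parallel bands of weights $w$ and $w'$, the $c$th curve forking into the $c$th curves of these two. Draw the upper fork tidily and the lower fork as its mirror image, so that their defects cancel. Now surround the upper fork by a rectangle of weight $w''$. Its top crosses the single band and its bottom crosses the two bands.

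For (3) take a tall rectangle of weight $w$ and a wide one of weight $w'$ forming a plus sign. They cross four times, with alternating signs. Surround one of these four places by a small square address band of weight $\lambda'-\lambda$. It crosses each of the two height bands twice, with opposite signs.

Each point of these pictures lies in at most two height bands or in a fork, so its state is level.
\end{proof}

\begin{proof}[Proof of Proposition \ref{patterns}]
We use constants $1\ll m\ll m'\ll C_0$, chosen in this order in terms of $n$, $\rho$ and $r$. Each $L_i$ has index $d$. The first two steps are done on each torus separately, and we drop the index $i$.

\medskip
\noindent{\bf Step (i)}\quad Choose a reduced basis $u,u'$ of $L$, so the angle between them lies in $[\pi/3,2\pi/3]$. Choose their signs so that $a=\phi(u)$ and $a'=\phi(u')$ are non-negative. On $\R^2/L$ take an odd number of equally spaced closed geodesics parallel to $u'$, and an odd number parallel to $u$, cutting the torus into parallelograms with sides between $m'$ and $2m'$. Replace each geodesic by a band within distance $O(n\rho)$ of it. Do this so that bands meet only near the grid points, and so that near every grid point the underlying picture is the same, with the first family vertical and the second horizontal.

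In the first family let three consecutive bands have weights $a\varepsilon_1,a\varepsilon_2,a\varepsilon_3$ and point to the side of $u$. Let the rest be address bands of weight $(1,0)$, the first half directed one way and the second half the other. Thus along $u$ the first address coordinate rises from $0$ and falls back to $0$. Treat the second family in the same way, using $a'$ and $(0,1)$. This defines a tidy pattern for $(L,\phi)$ with level states. Each $F_c$ takes each address on at most four regions of bounded size. The contributions to the defect from an address band and from the oppositely directed band between the same two values cancel. So the defect is
\[\Delta_0=\pm\sum_{\alpha,\beta=1}^3[a\varepsilon_\alpha,a'\varepsilon_\beta]\]
at the address $(0,0)$.

\medskip
\noindent{\bf Step (ii)}\quad Ignore addresses for a moment, and regard (1) and (2) of Lemma \ref{bubbles} as relations among formal symbols. They make $[\ ,\ ]$ antisymmetric and additive in each variable. If $x=2x'+x''$ with $x''\in\{0,1\}$, then a bounded number of these relations give
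\[[x\varepsilon_\alpha,y\varepsilon_\beta]+[\varepsilon_\alpha,z\varepsilon_\beta]\equiv[x'\varepsilon_\alpha,2y\varepsilon_\beta]+[\varepsilon_\alpha,(z+x''y)\varepsilon_\beta].\]
Iterating gives $[a\varepsilon_\alpha,a'\varepsilon_\beta]\equiv[\varepsilon_\alpha,aa'\varepsilon_\beta]$. In the same way, for $z\ge0$,
\[[\varepsilon_\alpha,z\varepsilon_\beta]\equiv[z\varepsilon_\alpha,\varepsilon_\beta]\equiv-[\varepsilon_\beta,z\varepsilon_\alpha].\]
Taking $z=aa'$ cancels the terms of $\Delta_0$ with $\alpha\ne\beta$ in pairs. Taking $z=aa'/2$ kills the other terms. So there is a sequence of formal sums $\Delta_0,\Delta_1,\dots,\Delta_S=0$, each differing from the last by one relation. Each has a bounded number of terms, and $S=O(\log|\gamma|+\log d)$. (Compare Kenyon's logarithmic tilings of rectangles by squares \cite{Kenyon}.)

Pack the complement of the bands with disjoint $m\times m$ squares, called {\em pads}, which cover all but a fraction $O(m/m')$ of the torus. Use the same number $p$ of pads on every torus. Then $p\ge d/2m^2$, and this exceeds $S$ if $C_0$ is large. Just inside the $l$th pad draw an address band which changes the address to $\lambda_l=(-l,0)$. Put $\lambda_0=(0,0)$. For $1\le l\le S$ use Lemma \ref{bubbles} in the $l$th pad to move each term of $\Delta_{l-1}$ from $\lambda_{l-1}$ to $\lambda_l$, and to change $\Delta_{l-1}$ into $\Delta_l$. The pattern now has defect zero.

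\medskip
\noindent{\bf Step (iii)}\quad It remains to make $\mu_0(F^i)$ independent of $i$. The pictures in a pad fit in a margin whose width depends only on $n$ and $\rho$. Removing this margin leaves an {\em inner square}. On the $l$th inner square the state is constant, and it is the same on every torus. Let $E_i$ be the set of points of $\Z^2/L_i$ outside the inner squares. These sets have equal size, which is as small a fraction of $d$ as we please. Assign the points of each $E_i$ to the numbers $1,\dots,p$ as evenly as possible, so that the number $q_l$ assigned to $l$ does not depend on $i$.

Suppose $x\in E_j$ is assigned to $l$. On every torus draw nested squares $I_1\supset\dots\supset I_n$ in the $l$th inner square, of fixed sizes and with boundaries $20\rho$ apart. On each torus other than the $j$th, enlarge every $I_c$ by one adjacent lattice point. On $I_c$ replace the $c$th entry of the pattern by $F^j_c(x)$, after translating the heights of $F^j(x)$ so that its first entry has the height of the inner square. There is room to do this disjointly for all $x$. No crossings are created, all states remain level, and each address is still used a bounded number of times.

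The enlargement does not change the size of $I_c\setminus I_{c+1}$. It adds one copy of the state of $F^j(x)$ and removes one copy of the state of the inner square. So on every torus $\mu_0$ is the sum of the same three terms: the states of the points of $E_1\sqcup\dots\sqcup E_r$; the states in the inner squares when the $I_c$ are not enlarged; and, for each $l$, the state of the $l$th inner square with coefficient $-(r-1)q_l$. Lemma \ref{defect} now completes the proof.
\end{proof}

\section{Virtually special fillings}

If $v=gv_i$ put $Z_v=g\langle\gamma_i\rangle g^{-1}$, and for all other vertices put $Z_v=1$. These groups generate a normal subgroup $Z$, and $\pi_1M(\gamma)=G/Z$. The {\em $\alpha$--height} of a label is the $\alpha$th coordinate of its height.

\begin{lemma}\label{labels}
There is $C$ such that, if every $|\gamma_i|>C$, there are a subgroup $G'<G$ of index at most $C\log|\gamma|$, a homomorphism $\phi\colon G'\to\Z^3$, and a label $f(W)$ for each hyperplane $W$ of $X$, with the following properties.
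\begin{enumerate}
\item $f(gW)=f(W)+\phi(g)$ for $g\in G'$, and hyperplanes which cross have different names.
\item For each $v$ we have $Z_v\le G'$, and $Z_v$ is the kernel of $\phi$ on $G'\cap G_v$.
\item For each $W$ there is $\alpha$ such that $W$, the hyperplanes crossing $W$, and the hyperplanes crossing those, all have the same $\alpha$--height.
\item Let $e,e'$ be edges at $v$ dual to $W,W'$, and let $W''$ equal or cross $W$. Suppose $W'$ and $W''$ have the same tag, the same address, and the same $\alpha$--height for some $\alpha$. Then there is $y\in Z_v$ such that $ye'=e$ if $W''=W$, and $ye'$ spans a square with $e$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $P_i=\Z^2$ acts freely on $\cN(v_i)$ with finitely many orbits. Choose an equivariant map $z\colon\cN(v_i)\to\Z^2$. Choose $\rho$ so that $z(\xi)-z(\bar e)\in[-\rho,\rho]^2$ whenever $e$ is an edge at some $v_i$ and $\xi\in B(\bar e,R)$. Only finitely many elements of $P_i$ move some point of $\cN(v_i)$ a distance at most $2R$. Call a non-zero $y\in P_i$ {\em short} if it is one of these, or if its length is less than the constant $C_0$ of Proposition \ref{patterns}.

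When all the $\gamma_i$ are long, the product of $|\det(\gamma_i,y)|$ over all $i$ and all short $y\in P_i$ is non-zero, and is at most a fixed power of $|\gamma|$. For large $x$ the product of the primes between $x$ and $2x$ exceeds $e^{x/2}$. So there is a prime $d$ dividing none of these determinants, with $C_0\log|\gamma|\le d=O(\log|\gamma|)$. The lattices $L_i$ then contain no short element. Let $F^i$ be the patterns given by Proposition \ref{patterns}.

Balls of radius $2R$ have at most $n$ vertices, so greedy coloring gives an $L_i$--invariant map $\nu$ from $\cN(v_i)$ to the names which separates points at distance at most $2R$. In the same way choose an $L_i$--invariant map $\nu'\colon\cN(v_i)\to\{1,\dots,n'\}$ which separates such points. We also require $\nu'$ to separate $\xi$ from $\xi'$ if they lie in different $L_i$--orbits and $F^i_c(\pm z(\xi))$ and $F^i_{c'}(\pm z(\xi'))$ have the same address, for some names and signs. By Proposition \ref{patterns}(1) this is possible with $n'$ independent of $\gamma$.

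Let $\Omega_{v_i}$ be the set of tuples
\[\omega=(\sigma,\sigma',\pm,x,h)\in\mathrm{Sym}(n)\times\mathrm{Sym}(n')\times\{+,-\}\times\Z^2\times\Z^3,\]
where $(x+y,h)$ is identified with $(x,h\pm\phi_i(y)(1,1,1))$ for $y\in L_i$. Let $f_\omega(\xi)$ have name $c=\sigma\nu(x\xi)$, tag $\sigma'\nu'(x\xi)$, and address and height
\[F^i_c\big(\pm(x+z(\xi))\big)+h.\]
An element $y\in P_i$ acts by $x\mapsto x-y$, and $\Z^3$ acts on $h$. For one vertex $v$ in each remaining $G$--orbit the set $\cN(v)$ is finite. There we use the same formulas with $i=1$, with $z=0$, with $x\xi=\xi$, and with $\nu'$ injective, increasing $n'$ if necessary. Extend to all vertices by the action of $G$. Each $\Omega_v$ consists of $2\,n!\,n'!\,d$ free $\Z^3$--orbits.

We claim that $\Omega$ is a $k$--stack. Condition (S1) holds with $D=2\,n!\,n'!\,C_0$. For (S2) prescribe labels on $B=B(\bar e,R)$, with distinct names and distinct tags. For each sign and each $x$ there are exactly $(n-|B|)!\,(n'-|B|)!$ pairs $(\sigma,\sigma')$ giving these names and tags. Define a shift by $\delta_c=z(\xi)-z(\bar e)$ if $c$ is the name of $\xi\in B$, and $\delta_c=0$ for the other names. The number of choices of $(\pm,x,h)$ giving the prescribed addresses and heights is the number of terms of $\mu_\delta(F^i)+\mu_{-\delta}(F^i)$ which agree with them modulo $\Z^3$. By Proposition \ref{patterns}(2) this is the same at both ends of $e$, which proves the claim. By Proposition \ref{patterns}(3), some height coordinate of each $f_\omega$ is constant on $B$.

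Apply Proposition \ref{gluing} $k$ times. This gives a $0$--stack with the same labellings and with $O(d)$ orbits of $\Z^3$ over each vertex. Since $X$ is simply connected, every element of this stack extends to a unique parallel section. Fix such a section $v\mapsto\omega(v)$, and let $G'$ be the stabilizer of its $\Z^3$--orbit. The index of $G'$ is $O(d)$. Each $g\in G'$ translates the section by a vector, which we call $-\phi(g)$. For $v=gv_i$ the description of $\Omega_{v_i}$ shows that $G'\cap G_v=gL_ig^{-1}$ and $\phi(gyg^{-1})=\pm\phi_i(y)(1,1,1)$. This gives (2).

By (S3) the restriction of $f_{\omega(v)}$ to $B(\bar W,2)$ is the same for all vertices $v$ of the carrier of $W$. Let $f(W)$ be its value at $\bar W$. Passing to a vertex where two carriers meet, we see that its value at $\bar W'$ is $f(W')$ whenever $W'$ crosses $W$, or crosses a hyperplane which crosses $W$. This gives (1) and (3).

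In (4) the labelling $f_{\omega(v)}$ has the same tag and address at $\bar W'$ and $\bar W''$. By the choice of $\nu'$ we have $\bar W''=y\bar W'$ for some $y\in G'\cap G_v$. The heights differ by $\phi(y)$, which is a multiple of $(1,1,1)$ with a zero coordinate. Hence $y\in Z_v$, and Lemma \ref{kernel}(2) gives the conclusion.
\end{proof}

The next lemma adapts the embedding of Haglund and Wise \cite{HW}.

\begin{lemma}\label{embed}
The group $G'/Z$ embeds in a finitely generated right-angled Artin group of dimension at most $n+3$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ have one generator $a_W$ for each $G'$--orbit of hyperplanes, and three more generators $t_1,t_2,t_3$. The relations are that the $t_\alpha$ commute, that $a_W$ commutes with $a_{W'}$ if $W$ crosses $W'$, and that $t_\alpha$ commutes with $a_W$ if $W$ crosses a hyperplane of different $\alpha$--height. The bound on the dimension follows from Lemma \ref{labels}(1).

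For $h\in\Z^3$ write $t^h=t_1^{h_1}t_2^{h_2}t_3^{h_3}$. To an oriented edge dual to a hyperplane $W$ of height $h$ assign $t^ha_W^{\pm1}t^{-h}$, with the sign given by the transverse orientation. If $W$ crosses $W'$, of height $h'$, then $t^{h-h'}$ commutes with $a_W$. So the elements assigned to adjacent sides of a square commute. The product $\pi(v,v')$ along an edge path therefore depends only on its ends. Fix $v$ and put
\[\theta(g)=\pi(v,gv)\,t^{\phi(g)}.\]
By Lemma \ref{labels}(1) this is a homomorphism $G'\to\mathcal A$. If $g$ fixes a vertex then $\theta(g)$ is conjugate to $t^{\phi(g)}$. Hence $\theta(Z)=1$.

Suppose $\theta(g)=1$. Among all elements of $Zg$, choose $g$ so that there is a path $e_1\cdots e_l$ from $v$ to $gv$ with $l$ least. If $l=0$ then $g\in Z_v$ by Lemma \ref{labels}(2), as required. Suppose $l>0$, and let $e_s$ be dual to $W_s$, of height $h(s)$. The word
\[t^{h(1)}\,a_{W_1}^{\pm1}\,t^{h(2)-h(1)}\,a_{W_2}^{\pm1}\cdots a_{W_l}^{\pm1}\,t^{\phi(g)-h(l)}\]
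is trivial in $\mathcal A$, so it can be reduced to the empty word by commutations and cancellations. Thus its letters can be matched in inverse pairs, so that interleaved pairs belong to distinct commuting generators. Choose a matched pair $a_{W_i}^{\pm1},a_{W_j}^{\mp1}$ with $j-i>0$ least. For $i<s<j$ the letter of $W_s$ is matched outside this pair, so some $G'$--translate of $W_s$ crosses $W_i$.

Take $\alpha$ from Lemma \ref{labels}(3) for $W_i$. Then $t_\alpha$ commutes with none of $a_{W_i},\dots,a_{W_j}$. A letter $t_\alpha^{\pm1}$ between the chosen pair would be matched in a different block $t^h$, so its pair would interleave with the pair of one of these generators. Hence there is no such letter. So $W_i,\dots,W_j$, and all hyperplanes crossing $W_i$, have the same $\alpha$--height.

Now apply Lemma \ref{labels}(4) to $e_i^{-1}$ and $e_{i+1}$. For $W''$ take $W_i$ if $j=i+1$, and otherwise a $G'$--translate of $W_{i+1}$ which crosses $W_i$. We obtain $y\in Z$ fixing the common vertex of these edges. Replace $e_{i+1}\cdots e_l$ by its image under $y$, and $g$ by $yg$. This changes neither the $G'$--orbits nor the labels of the $W_s$. If $j>i+1$ then $e_i$ and $e_{i+1}$ are now adjacent sides of a square. Pushing the path across this square moves $W_i$ one place closer to $W_j$, and we repeat the argument of this paragraph. When $j=i+1$ the new path backtracks. This contradicts the choice of $l$.
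\end{proof}

The lower bound is a quantitative form of Hatcher's argument \cite{Hatcher} that there are finitely many boundary slopes.

\begin{lemma}\label{slopes}
Suppose $r=1$. There is $C$ with the following property. If a cover $N\to M$ of degree $d$ contains an essential surface $S$ whose boundary is a non-empty union of lifts of $\gamma$, then $|\gamma|\le e^{Cd}$.
\end{lemma}

\begin{proof}
Triangulate $M$ so that the edges in $\partial M$ form a union of closed geodesics of a flat metric, and lift the triangulation to $N$. Put $S$ in normal form, with $\partial S$ meeting these geodesics minimally. Orient all the curves of $\partial S$ as lifts of $\gamma$. They then cross each edge in only one direction. So the branched surface obtained by identifying parallel normal discs of $S$ has an oriented boundary train track. Hatcher's argument shows that $\partial S_1\cdot\partial S_2=0$ for any two surfaces it carries, when their boundaries are oriented by this track. (The two ends of each arc of $S_1\cap S_2$ have opposite signs.)

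Let $\mathcal V$ be the real solution space of the matching equations in the disc types of $S$. It is spanned by positive integer solutions, since $S$ is one. Let the boundary tori of $N$ have degrees $d_1,\dots,d_m$ over $\partial M$. The boundary of $s\in\mathcal V$ on the $a$th torus projects to a class $\partial_as\in H_1(\partial M;\R)=\R^2$, which is linear in $s$. By the above,
\begin{equation}\label{isotropic}
\sum_a\det(\partial_as,\partial_as')/d_a=0\qquad\text{for all }s,s'\in\mathcal V.
\end{equation}

For $x\in\R^2$ let $J(x)$ be the matrix of the matching equations together with the equations $\det(x,\partial_as)=0$. Then $S\in\ker J(\gamma)$. We claim that the rank of $J(\gamma)$ is less than the generic rank of $J(x)$. Otherwise there is a continuous family $s(x)\in\ker J(x)$, for $x$ near $\gamma$, with $s(\gamma)=S$. Write $\partial_as(x)=c_a(x)x$. Then \eqref{isotropic} gives
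\[\det(\gamma,x)\sum_ac_a(\gamma)c_a(x)/d_a=0.\]
The sum is positive for $x$ near $\gamma$, because $\partial S\ne\emptyset$. This contradiction proves the claim.

Thus some minor of $J(x)$ is a non-zero homogeneous integer polynomial which vanishes at $\gamma$. Since $\gamma$ is primitive, its coordinates are bounded by the largest absolute value of a coefficient. There are $O(d)$ matching equations, each with at most four terms. The row for the $a$th torus has coefficients of total size $O(d_a)$, and $\sum d_a=d$. So the coefficients of every minor are at most $e^{O(d)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Thurston's Dehn surgery theorem \cite{Thurston} we may assume that $M(\gamma)$ is hyperbolic and that the cores are geodesics. The cover corresponding to $G'/Z$ has the required degree by Lemma \ref{labels}, and is special by Lemma \ref{embed}. The components of the pre-image of the cores correspond to the infinite cyclic groups $(G'\cap G_v)/Z_v$. By Lemma \ref{labels}(2) the map $\phi$ is injective on each of these. This proves (1).

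For (2) consider a special cover of degree $d$, and let $N$ be the corresponding cover of $M$. A component of the pre-image of the core gives a non-trivial element of the Artin group. Choose a generator occurring in its cyclically reduced form. The Artin group is an HNN extension with this generator as stable letter, and the element is hyperbolic on the Bass--Serre tree. So $\pi_1N$ acts on a tree with all lifts of $\gamma$ acting trivially. Each boundary subgroup either fixes a vertex, or has the multiples of $\gamma$ as its only elliptic elements. The second case occurs. The usual construction of a surface dual to an action on a tree \cite[Section 2.3]{CS} gives an essential surface which misses the tori of the first kind. It meets those of the second kind, and does so in lifts of $\gamma$. Now apply Lemma \ref{slopes}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
Every closed hyperbolic three-manifold has a special finite cover \cite{Agol}. So if the corollary fails there is a sequence of distinct manifolds, of volume at most $V$, for which the least degree of a special cover divided by $\log(2+1/\epsilon)$ tends to infinity. By the theorem of J{\o}rgensen and Thurston \cite{Thurston}, a subsequence consists of fillings $M(\gamma)$ of one cusped manifold, with every $|\gamma_i|\to\infty$. The $i$th core is a geodesic of length comparable to $|\gamma_i|^{-2}$, by Neumann and Zagier \cite{NZ}. Hence $\log|\gamma|=O(\log(2+1/\epsilon))$, which contradicts Theorem \ref{main}(1).
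\end{proof}

\end{document}
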